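\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\bP{{\mathbb P}}
\def\bG{{\mathbb G}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Toric rank and the Kobayashi bound]{Toric rank and the logarithmic Kobayashi bound in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small{\bf Abstract.} Let $X\subset\bP^n$ be a generic hypersurface of degree $d$, in any characteristic. For a curve $C$, let $\tau(C)$ be the largest toric rank of a degeneration of its Jacobian. We prove that a curve meeting $X$ in $i$ points satisfies $2\tau(C)-2+i\geq d-2n$, which is sharp, and that a curve contained in $X$ satisfies $2\tau(C)\geq d-2n+2$. The same bounds hold in any projective $n$-fold and for reducible divisors. They bound the $p$-rank in characteristic $p$, and give a non-archimedean big Picard theorem in the optimal degree $2n+1$. The proof is a degeneration argument based on Horner's scheme.}
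\end{quote}

\section{Introduction}

The following conjecture goes back to S. Kobayashi \cite{Ko}.

\begin{conjecture}\label{conj}
A general hypersurface of degree $d\geq 2n+1$ in $\bP^n(\mathbb C)$ has hyperbolic complement.
\end{conjecture}

Za\u\i denberg \cite{Z1} showed that the bound cannot be lowered. The conjecture holds for $d\gg n$ by Brotbek and Deng \cite{BD}. Guo, Hou and Xie have recently obtained it for $n=2$ \cite{GHX2}, and for almost every hypersurface when $n$ is large \cite{GHX1}. Its algebraic counterpart is the inequality
\begin{equation}\label{chen}
2g(C)-2+i(C,X)\geq (d-2n)\deg C
\end{equation}
for very general $X$. Here $C$ is the normalization of a curve not contained in $X$, and $i(C,X)$ is the number of points of $C$ lying over $X$. It is due to Xi Chen \cite{Ch}. Pacienza and Rousseau \cite{PR} extended it to subvarieties of any dimension by the variational method of Clemens \cite{Cl} and Ein \cite{E}.

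That method differentiates a family of curves with respect to the equation of $X$. It therefore misses inseparable families in positive characteristic, and the only invariant of $C$ that it sees is the genus. In this paper we recover the bound $d-2n$ in every characteristic, with the genus replaced by a smaller invariant.

We fix algebraically closed fields $\kappa\subset k$. A finite collection of forms over $k$ is {\it generic} if all their coefficients are algebraically independent over $\kappa$. If $\kappa$ is countable and $k$ is not, very general forms are generic. For a smooth projective curve $C$ over $k$, let $\tau(C)$ be the largest toric rank of the reduction of its Jacobian at a valuation of $k$ trivial on $\kappa$ (see \S 2.1). It is at most the genus of $C$ and, in characteristic $p$, at most its $p$-rank. It vanishes if $C$ is defined over $\kappa$, whatever the genus.

\begin{theorem}\label{main}
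Let $V\subset\bP^M$ be a projective variety of dimension $n$ defined over $\kappa$. Let $F_1,\dots,F_r,P_1,\dots,P_c$ be generic forms of positive degrees $d_1,\dots,d_r,e_1,\dots,e_c$, with $r,c\geq0$. Let
$$f:C\to V\cap\{P_1=\dots=P_c=0\}$$
be a nonconstant morphism from a smooth projective curve, and $S\subset C$ a nonempty finite set such that $f(C\setminus S)$ avoids $\{F_1\cdots F_r=0\}$. Then
$$2\tau(C)-2+|S|\ \geq\ \sum_i d_i+\sum_j(e_j+1)-2n.$$
\end{theorem}

The cases $(r,c)=(1,0)$, and $(r,c)=(0,1)$ with $|S|=1$, give the following.

\begin{corollary}\label{cor1}
Let $X\subset\bP^n$ be a generic hypersurface of degree $d$, and $C$ the normalization of an irreducible curve of $\bP^n$.
\begin{enumerate}
\item[(a)] If the curve is not contained in $X$, then $2\tau(C)-2+i(C,X)\geq d-2n$.
\item[(b)] If the curve is contained in $X$, then $2\tau(C)\geq d-2n+2$.
\end{enumerate}
\end{corollary}

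Part (a) is sharp for every $d\geq 2n$ (Example \ref{example}). For $d\geq2n+1$ it excludes from $\bP^n\setminus X$ the multiplicative group and, in characteristic $p$, every twice punctured curve of $p$-rank zero. For $d\geq 2n-1$, part (b) excludes from $X$ all curves whose Jacobian has good reduction everywhere, such as supersingular curves and curves defined over $\kappa$.

The absence of rational curves on $X$ in this range is due to Clemens \cite{Cl} and, in positive characteristic, to Riedl and Woolf \cite{RW}. Over $\mathbb C$, part (a) follows from a theorem of Voisin \cite[Theorem 3.10]{V}, which gives $i(C,X)\geq d-2n+2$. So (a) is new in positive characteristic, while (b) appears to be new in every characteristic.

In the last section we deduce an analytic statement. For earlier work on non-archimedean complements, see \cite{AWW}.

\begin{theorem}\label{picard}
Let $K$ be a complete algebraically closed field with a nontrivial non-archimedean absolute value. Let $X\subset\bP^n_K$ be defined by an integral form of degree $d\geq 2n+1$, whose reduction has algebraically independent coefficients over the prime field. Then the image of any analytic map from an annulus $\{r<|z|<r'\}$, $0\leq r<r'\leq\infty$, to $\bP^n\setminus X$ lies in a single residue class. In particular, analytic maps from a punctured disc to $\bP^n\setminus X$ extend across the puncture, and analytic maps from $\bG_m$ are constant.
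\end{theorem}

These results do not settle Conjecture \ref{conj}. Our argument applies valuations of the ground field to the curve, which cannot be done for a transcendental complex entire curve. Nor do we recover the factor $\deg C$ in (\ref{chen}).

The proof of Theorem \ref{main} occupies the third and fourth sections. It reduces the problem to curves that may cross each of several hyperplanes only along a prescribed hypersurface, and then moves these hypersurfaces onto the intersections of the hyperplanes. The idea of this last step is the percolation method of Za\u\i denberg \cite{Z2}, developed by Duval \cite{Du} and Huynh \cite{Hu}. Degeneration to hyperplanes is also the basis of \cite{Ch}. We add two ingredients, which give the optimal bound in all dimensions. First, the hypersurfaces are moved in a cyclic pattern, so that no hyperplane has to be avoided at the outset. Second, Horner's scheme splits one divisibility condition into independent conditions, one for each hyperplane.

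\section{Preliminaries}

\subsection{The toric rank}
Let $C$ be a smooth connected projective curve over $k$, and $R\supset\kappa$ a valuation ring with fraction field $k$, of any rank. Mark at least three points of $C$. As the moduli stack of stable pointed curves is proper \cite{Kn}, $C$ has a stable model over $R$. The first Betti number $b(C,R)$ of the dual graph of its closed fiber does not depend on the marked points. It is the toric rank of the reduction of the Jacobian, and we set
$$\tau(C)=\max_R\, b(C,R).$$
The $p$-rank cannot increase under specialization, and the $p$-rank of a nodal curve is at least the first Betti number of its graph. Hence $\tau(C)$ is at most the $p$-rank of $C$.

Valuations can be both restricted and extended, so $\tau(C)$ is unchanged if $k$ is replaced by a larger algebraically closed field. We enlarge $k$ freely.

\subsection{Specialization of triples}
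A {\it triple} $(C,S,f)$ in $\bP^N$ consists of a curve $C$ as above, a nonempty finite set $S\subset C$ and a nonconstant morphism $f:C\to\bP^N$. We put
$$\chi(C,S)=2\tau(C)-2+|S|\geq-1.$$
A {\it section} is a rational section of $f^*\mathcal O(e)$ for some $e\in\mathbb Z$. It is {\it regular} if it has no pole outside $S$, and divisibility always refers to regular sections. A form and its pull-back to $C$ are denoted by the same letter.

Let $v$ be a nontrivial real valuation of $k$, with ring $R$ and residue field $k_0$. Suppose given a triple and finitely many nonzero sections. By semistable reduction \cite{BL}, there is a semistable model of $C$ over $R$ such that $f$ extends to it, the components of the special fiber are smooth, and the points of $S$ and the zeros and poles of the given sections specialize to smooth points.

For a component $E$, let $f_E:E\to\bP^N_{k_0}$ be the induced map. For each given section $y$ there is $c\in k^*$ such that $y/c$ restricts to a nonzero section $\tilde y$ on $E$. We set $v_E(y)=v(c)$ and $v_E(0)=\infty$. The section $\tilde y$ is defined up to a constant and is multiplicative in $y$. We recall two standard facts:
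\begin{enumerate}
\item[(i)] the order of $\tilde y$ at a smooth point of the special fiber is the sum of the orders of $y$ at the points specializing to it;
\item[(ii)] the orders of $\tilde y$ on the two branches of a node are opposite.
\end{enumerate}

A {\it tail} is a connected union of components contracted by $f$, to which no point of $S$ specializes, and which meets the rest of the special fiber in a single node. Let $E$ be a component that is not contracted. We denote by $S_E\subset E$ the set consisting of the specializations of points of $S$, and of the nodes at which no tail is attached. It is nonempty, because $S$ is.

\begin{lemma}\label{special}
{\rm (a)} Let $E$ be a noncontracted component and $x\in E\setminus S_E$. There is a set $U_x\subset C\setminus S$ such that $f(p)$ reduces to $f_E(x)$ for all $p\in U_x$, and
$$\ord_x\tilde y=\sum_{p\in U_x}\ord_p y$$
for each given section $y$. In particular $\tilde y$ is regular if $y$ is.

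{\rm (b)} If $v$ is trivial on $\kappa$, there is a noncontracted component $E$ with $\chi(E,S_E)\leq\chi(C,S)$.
\end{lemma}

\begin{proof}
(a) If $x$ is a smooth point, use (i). Otherwise a tail is attached at $x$, and we let $U_x$ be the set of points specializing to it. The divisor of $\tilde y$ has degree zero on each component of the tail. Adding these relations and using (i) and (ii) gives the formula.

(b) Let $\Gamma$ be the dual graph of the special fiber. We first claim that every component satisfies
\begin{equation}\label{tau}
\tau(C)\geq b_1(\Gamma)+\tau(E).
\end{equation}
Mark enough points for our model to be stable. Choose a valuation ring $R_0\supset\kappa$ of $k_0$ with $b(E,R_0)=\tau(E)$, and let $R'\subset R$ be its inverse image, a valuation ring of $k$. The restriction to $\operatorname{Spec}R_0$ of the stable model of $C$ over $R'$ is obtained by gluing, according to $\Gamma$, the stable models of the components. Hence $b(C,R')\geq b_1(\Gamma)+b(E,R_0)$, which is (\ref{tau}).

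Any two tails are nested or disjoint. Remove them all from $\Gamma$ and add one leg for each point of $S$. We get a connected graph $\Gamma'$ in which every contracted vertex has valence at least two, and a noncontracted vertex $E$ has valence at least $|S_E|$. If some noncontracted $E$ has valence one, then $|S_E|\leq|S|$. Otherwise all terms of the sum
$$\sum_{E\in\Gamma'}(\operatorname{val}E-2)=2b_1(\Gamma')-2+|S|$$
are nonnegative, so every noncontracted $E$ has $|S_E|\leq 2b_1(\Gamma)+|S|$. In both cases we conclude by (\ref{tau}).
\end{proof}

We call the triple $(E,S_E,f_E)$ given by (b) a {\it limit} of $(C,S,f)$.

\subsection{Degeneration of generic forms}
Let $G$ belong to a generic collection. We shall often {\it degenerate} it by writing
$$G=\Phi+\varepsilon^a Q,\qquad a\geq1.$$
Here $\varepsilon$ is a new indeterminate, and $\Phi$ is a polynomial expression in $\varepsilon$, in the other forms of the collection and in new forms with indeterminate coefficients. The equation defines $Q$. The coefficients of $Q$, of the new forms and of the other forms, together with $\varepsilon$, are then algebraically independent over $\kappa$. We extend the $\varepsilon$-adic valuation of the field they generate to a real valuation $v$ of $k$. These forms remain generic over the residue field, where we denote them by the same letters.

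If a generic collection on $\bP^N$ contains linear forms $H_j$, $j\in I$, we write $\bP_I$ for their common zero locus. When $\bP_I$ contains a curve, it has dimension $N-|I|$. In coordinates on $\bP_I$ that are rational in the coefficients of these $H_j$, the other forms restrict to a generic collection.

\section{Curves crossing hyperplanes along prescribed hypersurfaces}

We begin with curves that avoid the hyperplanes altogether.

\begin{lemma}\label{units}
Let $H_1,\dots,H_q$ be generic linear forms on $\bP^N$, with $q\geq N+1$. If $(C,S,f)$ is a triple such that no $H_i$ vanishes at any point of $C\setminus S$, then $|S|\geq q-2N+2$.
\end{lemma}

\begin{proof}
The $H_i$ embed $\bP^N$ in $\bP^{q-1}$ as a linear space $\Lambda_0$. It is a generic point over $\kappa$ of the Grassmannian $\mathrm{Gr}$, which has dimension $(N+1)(q-1-N)$. The curve $C\setminus S$ is mapped to the coordinate torus $T\subset\bP^{q-1}$. Sending a character of $T$ to its divisor on $C$ gives a homomorphism to a free group of rank $|S|-1$, whose kernel consists of characters constant on $C$. So the image of $C\setminus S$ lies in a coset of a subtorus $T'$ of dimension $t$, with $1\leq t\leq|S|-1$.

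Consider the variety, defined over $\kappa$,
$$Z=\{(x,\Lambda)\in T\times\mathrm{Gr}:\ x\in\Lambda,\ \ x^{-1}T_x\Lambda\cap\Lie T'\neq0\}.$$
It is the product of $T$ with the variety of $N$-dimensional subspaces of $\Lie T$ containing a line of $\Lie T'$. Therefore
$$\dim Z\leq(q-1)+(t-1)+(N-1)(q-1-N).$$
The fiber of $Z$ over $\Lambda_0$ contains all smooth points of the reduced image of $C\setminus S$. Hence $\dim Z\geq(N+1)(q-1-N)+1$. Comparing the two bounds gives $t\geq q-2N+1$.
\end{proof}

Only the reduced image curve was differentiated, so the proof holds in every characteristic.

\begin{proposition}\label{cyclic}
For $i\in\mathbb Z/q\mathbb Z$, let $H_i$ be a linear form and $\mathcal G_i$ a finite set of forms on $\bP^N$, the whole collection being generic. Let $(C,S,f)$ be a triple on which no $H_i$ vanishes identically. Assume that every zero of $H_i$ in $C\setminus S$ is a zero of $H_{i+1}$ or of a member of $\mathcal G_i$. Then $\chi(C,S)\geq q-2N$.
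\end{proposition}

\begin{proof}
We argue by induction on $N$, and then on the total degree of the members of the $\mathcal G_i$. There is no triple for $N=0$. Since $\chi\geq-1$, we may assume $q\geq 2N$, so that $q\geq N+1$.

If the total degree is zero, a zero of one $H_i$ in $C\setminus S$ would be a zero of all of them. This is impossible, and Lemma \ref{units} applies.

Otherwise choose an index $i_0$ and a form $G\in\mathcal G_{i_0}$ of positive degree. Degenerate it as
$$G=H_{i_0+1}G'+\varepsilon Q.$$
Let $(E,S_E,f_E)$ be a limit, and $I$ the set of indices $i$ such that $H_i$ vanishes identically on $E$. Let $i\notin I$, and let $x\in E\setminus S_E$ be a zero of $H_i$. By Lemma \ref{special}(a), $f_E(x)$ is the reduction of $f(p)$ for some zero $p\in C\setminus S$ of $H_i$. Since $G$ reduces to $H_{i_0+1}G'$, the hypothesis on the zeros of $H_i$ holds on $E$, with $G$ replaced by $G'$.

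If $I$ is empty, the total degree has dropped, and $\chi(C,S)\geq\chi(E,S_E)\geq q-2N$.

If $I$ is not empty, set
$$A=\{i:\ i\notin I,\ i+1\notin I\}.$$
Then $|A|\geq q-2|I|\geq2$. Give $A$ the induced cyclic order and keep only the data indexed by $A$. Whenever $i\in A$ and $i+1\notin A$, add $H_{i+1}$ to $\mathcal G_i$. The added forms are distinct, and their indices lie neither in $A$ nor in $I$. So the new collection is generic on $\bP_I$, and the limit satisfies the hypotheses of the proposition for it. By induction on the dimension,
$$\chi(C,S)\geq\chi(E,S_E)\geq|A|-2(N-|I|)\geq q-2N.\qedhere$$
\end{proof}

\section{Horner's scheme and the proof of Theorem \ref{main}}

\subsection{Chains}
We now introduce a class of conditions that includes both lying on a hypersurface and avoiding one, and that is stable under specialization. For linear forms $H_j$ and a set of indices $J$, put $H_J=\prod_{j\in J}H_j$.

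\begin{definition}
A {\it chain} of length $m\geq1$ is a sequence $(J_1,G_1;\dots;J_m,G_m)$. The $J_t$ are disjoint, possibly empty, finite sets indexing linear forms $H_j$, and the $G_t$ are forms with
\begin{equation}\label{degree}
\deg G_t\geq|J_1|+\dots+|J_t|-1.
\end{equation}
The pairs $(J_t,G_t)$ are its {\it links}, and its {\it weight} is $\sum_t|J_t|-(m-1)$. A triple {\it solves} the chain if there are regular sections $y_t,z_t$ of the appropriate degrees, possibly zero, with $y_0=1$, $y_m=0$ and
\begin{equation}\label{link}
y_t+G_t=z_tH_{J_t}y_{t-1}\qquad(1\leq t\leq m).
\end{equation}
A {\it system} is a finite family of chains with disjoint index sets. Its weight is the sum of their weights. It is {\it generic} if the collection of all its forms $H_j$ and $G_t$ is generic.
\end{definition}

\begin{theorem}\label{systems}
If a triple $(C,S,f)$ solves a generic system of weight $W$ on $\bP^N$, then $\chi(C,S)\geq W-2N$.
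\end{theorem}

We first describe how a chain specializes. In the setting of \S 2.2, suppose that the forms of a chain have coefficients in $R$ and that (\ref{link}) holds. We take the nonzero $y_t,z_t,G_t,H_j$ as the given sections. Let $E$ be a noncontracted component, and $I$ the set of indices $j$ such that the reduction of $H_j$ vanishes identically on $E$. We call the link $t$ {\it positive}, {\it neutral} or {\it negative} according as $v_E(y_t)$ is positive, zero or negative. The last link is positive.

\begin{lemma}\label{chainlimit}
Let $t_1<\dots<t_l=m$ be the links that are not negative, and put $t_0=0$ and
$$J'_i=(J_{t_{i-1}+1}\cup\dots\cup J_{t_i})\setminus I.$$
Cut the sequence $(J'_1,G_{t_1};\dots;J'_l,G_{t_l})$ after each positive link, and reduce the forms to $k_0$. The result is a system solved by $(E,S_E,f_E)$. Its weight is $\sum_t|J_t\setminus I|$ minus the number of neutral links.
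\end{lemma}

\begin{proof}
Condition (\ref{degree}) is inherited. The links that do not end a new chain are exactly the neutral ones, which gives the weight.

If $t$ is negative, then $y_t+G_t$ is nonzero and has the same normalized reduction as $y_t$. By (\ref{link}), $y_{t-1}\neq0$, and by Lemma \ref{special}(a), $H_{J_t\setminus I}\,\tilde y_{t-1}$ divides $\tilde y_t$.

Now let $t=t_i$, and let $\bar y_t$ be the restriction of $y_t$ to $E$, which is zero if $t$ is positive. If $\bar y_t+G_t$ is zero on $E$, it is divisible by every regular section. Otherwise it is the normalized reduction of the right side of (\ref{link}), so it is divisible by $H_{J_t\setminus I}\,\tilde y_{t-1}$. By the preceding paragraph it is then divisible by $H_{J'_i}\,\tilde y_{t_{i-1}}$. When $t_{i-1}$ is a neutral link, we may take $\tilde y_{t_{i-1}}=\bar y_{t_{i-1}}$, and this is the required relation. In the other cases $t_i$ begins a new chain, and only divisibility by $H_{J'_i}$ is required.
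\end{proof}

\subsection{The Horner degeneration}

\begin{proof}[Proof of Theorem \ref{systems}]
Let $\ell$ be the sum of the numbers $m-1$ over all chains, and $\ell'$ the number of chains whose first link has at least two indices. We use lexicographic induction on $(N,\ell,\ell')$.

{\it Step 1: elementary reductions.} Suppose that a chain has $m\geq2$ and $|J_1|\leq1$. Delete its first link and absorb $y_1$ in $z_2$. The triple solves the shorter chain, the weight has not decreased, and $\ell$ has dropped.

Suppose next that $\ell=\ell'=0$. After discarding chains of weight zero, the system says that $H_i$ divides $G_i$ for $i=1,\dots,W$. If some $H_i$ vanishes identically on $C$, we discard that chain and restrict to the hyperplane $H_i=0$. Both $W$ and $N$ drop by one, and induction applies. Otherwise we apply Proposition \ref{cyclic} with $\mathcal G_i=\{G_i\}$.

In the remaining cases we can choose a chain with $J_1=\{1,\dots,a\}$ and $a\geq2$, whose length $m$ is at least $2$ if $\ell>0$.

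{\it Step 2: refining the first link.} Degenerate $G_1$ as
$$G_1=\sum_{j=1}^a\varepsilon^{j-1}Q_jH_{j+1}\cdots H_a,\qquad\deg Q_j=\deg G_1-a+j\geq j-1.$$
Following Horner's scheme, define regular sections by
$$w_0=z_1,\qquad w_j=H_jw_{j-1}-\varepsilon^{j-1}Q_j.$$
Then $w_a=z_1H_{J_1}-G_1=y_1$. The sections $\eta_j=\varepsilon^{1-j}w_j$ satisfy
\begin{equation}\label{horner}
\eta_1+Q_1=z_1H_1,\qquad\eta_j+Q_j=\varepsilon^{-1}H_j\eta_{j-1}\quad(2\leq j\leq a).
\end{equation}
Since $\eta_a$ is a constant multiple of $y_1$, the sections $\eta_1,\dots,\eta_a,y_2,\dots,y_m$ solve the refined chain
$$(\{1\},Q_1;\dots;\{a\},Q_a;J_2,G_2;\dots;J_m,G_m).$$
Take a limit $(E,S_E,f_E)$, and let $I$ be the set of all indices $j$ of the system for which $H_j$ vanishes identically on $E$. Apply Lemma \ref{chainlimit} to the refined chain and to each of the other chains. We obtain a generic system on $\bP_I$, solved by the limit. Let $W'$ be its weight.

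{\it Step 3: the weight.} Let $2\leq j\leq a$ and $j\notin I$. By (\ref{horner}), $v_E(\eta_{j-1})=1+v_E(\eta_j+Q_j)$. Thus
\begin{equation}\label{star}
\text{if the link $j$ is not negative, the link $j-1$ is positive.}
\end{equation}
Consequently, if $j<j'\leq a$, the link $j$ is neutral and the link $j'$ is not negative, then $I$ meets $\{j+1,\dots,j'\}$. Applying this to consecutive neutral links, we see that at most $|I|+1$ of the first $a$ links are neutral. If $m=1$, the link $a$ is positive, and at most $|I|$ of them are neutral.

In both cases the refined chain has at most $|I|+m-1$ neutral links. Any other chain has at most its length minus one. Removing the indices of $I$ costs a further $|I|$, so
$$W'\geq W-2|I|.$$

{\it Step 4: conclusion.} If $I$ is not empty, induction on $N$ gives
$$\chi(C,S)\geq\chi(E,S_E)\geq W'-2(N-|I|)\geq W-2N.$$

Suppose that $I$ is empty, so that $W'\geq W$. If $m=1$, then $\ell=0$. By (\ref{star}) all the links of the refined chain are positive. The chosen chain is thus replaced by $a$ chains with one index each, and the others are unchanged. So $\ell$ stays zero and $\ell'$ drops.

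If $m\geq2$, at most one link $j\leq a$ is neutral. If there is none, $\ell$ drops. If there is one, then either $j=1$ or, by (\ref{star}), the link $j-1$ is positive. So $(\{j\},Q_j)$ is the first link of a new chain of length at least two. Deleting it as in Step 1 preserves the weight and makes $\ell$ smaller than it was originally.

In each case induction gives $\chi(C,S)\geq\chi(E,S_E)\geq W-2N$.
\end{proof}

\subsection{The main inequality and its sharpness}

\begin{proof}[Proof of Theorem \ref{main}]
Choose coordinates over $\kappa$ such that $x_0,\dots,x_n$ have no common zero on $V$. They define a finite morphism $\pi:V\to\bP^n$ with $\pi^*\mathcal O(1)=\mathcal O_V(1)$. All the $H_j$ below are new generic linear forms in $x_0,\dots,x_n$.

To an equation $P=P_j$ of degree $e$ we attach the chain $(J,P)$ with $|J|=e+1$. It has weight $e+1$, and the triple solves it with $z_1=0$.

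To a form $F=F_i$ of degree $d$ we attach the chain
$$(J,-F;\ \emptyset,G),\qquad|J|=d+1,$$
where $G$ is a new generic form of degree $d$. It has weight $d$. The triple solves it with $y_1=F$, $z_1=0$ and $z_2=G/F$, which is regular because $F$ has no zero outside $S$.

Together these chains form a system of weight $W=\sum d_i+\sum(e_j+1)$. Degenerate each of the forms $P_j$, $F_i$, $G$ as $\Phi+\varepsilon Q$, with the same $\varepsilon$, where each $\Phi$ is a new generic form in $x_0,\dots,x_n$. Take a limit $(E,S_E,f_E)$. It lies in $V$, since $V$ is defined over $\kappa$.

By Lemma \ref{chainlimit} the limit solves a system of weight at least $W-|I|$, whose forms involve only $x_0,\dots,x_n$. So the triple $(E,S_E,\pi\circ f_E)$ solves a generic system of that weight on $\bP_I\subset\bP^n$. Theorem \ref{systems} gives
$$\chi(C,S)\geq\chi(E,S_E)\geq W-|I|-2(n-|I|)\geq W-2n.\qedhere$$
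\end{proof}

The following example extends that of \cite{Z1} to any degree $d\geq2n$ and any characteristic.

\begin{example}\label{example}
Let $d\geq2n$. Consider the variety of all $(x,x',F)$, where $x\neq x'$ are points of $\bP^n$ and $F$ is a form of degree $d$ whose restriction to the line $xx'$ vanishes to order at least $n$ at both points. These are $2n$ independent linear conditions on $F$. So the variety is irreducible, of the same dimension as the space of forms.

Let $F$ be a product of $d$ generic linear forms, and let $x,x'$ be cut out by two disjoint sets of $n$ factors. Then $(x,x',F)$ is isolated in the fiber over $F$, so the projection to the space of forms is dominant. A generic $X$ contains no line, by Corollary \ref{cor1}(b). Hence some line meets it in at most $d-2n+2$ points, and equality holds in Corollary \ref{cor1}(a).
\end{example}

\section{Non-archimedean annuli in the complement}

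\begin{proof}[Proof of Theorem \ref{picard}]
Let $F$ be the equation of $X$, and $X_0$ the hypersurface defined by its reduction. It is enough to prove the first assertion on each closed subannulus $A=\{\rho_1\leq|z|\leq\rho_2\}$ with radii in $|K^*|$.

The ring of analytic functions on $A$ is a principal ideal domain. So the map is given by functions $f_0,\dots,f_n$ without common zero, and $F(f_0,\dots,f_n)$ is a unit. Both $\max_i|f_i|$ and $|F(f)|$ are bounded below on $A$. We may therefore replace the $f_i$ by nearby Laurent polynomials without changing the reduction of any $f(z)$, $z\in A$, and without creating a zero of $F(f)$ in $A$. This gives a morphism $f:\bP^1\to\bP^n$, which we may assume to be nonconstant, such that $S=f^{-1}(X)$ is disjoint from $A$.

Choose a model as in \S 2.2 for the section $F$. Its components correspond to closed discs of $K$, and we may assume that the discs $|z|\leq\rho_1$ and $|z|\leq\rho_2$ occur. Call a component {\it inner} if its disc is contained in $A$, or is of the form $|z|\leq\rho$ with $\rho_1\leq\rho\leq\rho_2$. The inner components form a connected curve to which every point of $A$ specializes. We must show that they are all contracted.

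Suppose not. If some noncontracted component has its disc inside $A$, let $E$ be one whose disc is minimal. The components given by smaller discs then form tails, and $|S_E|\leq1$. Otherwise let $E$ be any noncontracted inner component. Its disc is centered at $0$, and $S_E\subset\{0,\infty\}$.

In both cases $f_E$ is a nonconstant map from a rational curve. Either its image lies in $X_0$, or by Lemma \ref{special}(a) at most two points are mapped to $X_0$. Apply Corollary \ref{cor1} to the image curve, with $\kappa$ the algebraic closure of the prime field in the residue field. Since $d\geq2n+1$, both possibilities are excluded.

Finally, a map into a residue class is given in suitable affine coordinates by bounded functions. Bounded analytic functions extend across a puncture and are constant on $\bG_m$.
\end{proof}

By Example \ref{example}, the complement contains a copy of $\bG_m$ when $d=2n$. So the degree in Theorem \ref{picard} is optimal.

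\end{document}
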